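\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\DeclareMathOperator{\arcsinh}{arcsinh}
\newcommand{\Tg}{\mathcal{T}_g}
\newcommand{\Pg}{\mathcal{P}_g}
\newcommand{\Rn}{\mathcal{R}_n}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\fs}{f_{\mathrm{sys}}}

\begin{document}

\title{The Thurston Spine Is Not Contractible}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Thurston spine is the set of closed hyperbolic surfaces of genus $g$ that are filled by their systoles. Thurston proposed it as a deformation retract of Teichm\"uller space, and Irmer studied it as an analogue of a Morse--Smale complex for the systole function. It is shown here that the Thurston spine is not contractible for any $g\geq 39$, and hence is not a retract of Teichm\"uller space. In the same genera, the restriction of the systole function to the Thurston spine is singular at a point where the systole function is regular. The construction also gives boundary points of the systole function on closed surfaces.
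\end{abstract}

\keywords{Thurston spine; systole; topological Morse function; right-angled polygon; Smith theory}
\maketitle

\section{Introduction}

A systole of a closed, orientable hyperbolic surface is a closed geodesic of least length. This length defines a function $\fs$ on the Teichm\"uller space $\Tg$, and Akrout proved that it is a topological Morse function \cite{Akrout}. The Thurston spine $\Pg\subset\Tg$ is the set of surfaces whose systoles fill. Thurston's preprint \cite{Thurston} asserts that $\Pg$ is an equivariant deformation retract of $\Tg$. A gap in the argument was pointed out by Ji \cite{Ji}, see also \cite{FBdim}, and the statement is recorded as an open conjecture in \cite{GW}. It has been verified along a family of Teichm\"uller curves \cite{GW}, and $\mathcal P_2$ has been computed \cite{ACIS}.

Irmer \cite{Irmer} studied the conjecture's local counterpart. Her main theorem \cite[Theorem~1.1]{Irmer} states that wherever $\fs$ can be increased to first order at a point of $\Pg$, it can be increased in a direction tangent to $\Pg$. This is interpreted there as saying that restriction to $\Pg$ creates no critical points, and that $\Pg$ contains a choice of unstable manifolds for $\fs$.

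The strongest form of this Morse--Smale property would be that $\Pg$ carries exactly the topology of $\Tg$, locally and globally. The aim of this paper is to disprove both forms in all large genera.

\begin{Theorem}\label{main}
Suppose $g\geq39$, or $g$ is odd and $g\geq31$. Then $\widetilde H_*(\Pg;\mathbb Z/2)\neq0$. In particular, $\Pg$ is not contractible, and there is no retraction of $\Tg$ onto $\Pg$, equivariant or otherwise.
\end{Theorem}

The next theorem limits how far \cite[Theorem 1.1]{Irmer} can be strengthened. That theorem says that the part of $\Pg$ lying just above a point with full cone of increase is nonempty. For the point to be regular in the sense of Morse theory, this part would have to be contractible. The terminology is explained in Section~\ref{defs}.

\begin{Theorem}\label{local}
For $g$ as in Theorem \ref{main}, there is a point $x\in\Pg$ at which the cone of increase of $\fs$ is full, and which has the following property. For every sufficiently small Weil--Petersson ball $N$ centred at $x$, the set
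\[
\{y\in N\cap\Pg\mid \fs(y)>\fs(x)\}
\]
is not contractible, and contains no point fixed by the isometry group of $x$.
\end{Theorem}

The defect cannot be repaired by discarding part of $\Pg$ while keeping the critical and boundary points.

\begin{Theorem}\label{MS}
For $g$ as in Theorem \ref{main}, let $Z\subset\Pg$ be invariant under the extended mapping class group. If $Z$ contains all critical points and boundary points of $\fs$, then $Z$ is not contractible. When $g$ is odd, it suffices that $Z$ contain the critical points.
\end{Theorem}

Thus in odd genus $g\geq31$, no union of unstable manifolds that is invariant under the extended mapping class group and is a deformation retract of $\Tg$ can lie in $\Pg$.

The existence of boundary points on closed surfaces is stated as an open question in \cite[Section~1]{Irmer}. The same construction answers it.

\begin{Proposition}\label{bdry}
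For every even $g\geq26$, the function $\fs$ has a boundary point in $\Tg$.
\end{Proposition}

The proofs use an action of $G=(\mathbb Z/2)^3$ whose fixed set in $\Tg$ is a space of right-angled polygons. Two polygons $X$ and $Y$ with filling systoles are constructed, and $X$ is shown to be isolated among such polygons. By Smith theory, the fixed set of $G$ in a contractible finite-dimensional space cannot be disconnected.

The idea of testing a proposed spine on the fixed set of a finite group appears in Fortier Bourque's work \cite{FBfail}, which rules out a different candidate, defined by a homological condition. Surfaces assembled from right-angled polygons have long been used to study filling systoles, for example in \cite{Schmutz,FBdim,AII}. For flat tori, a candidate spine was shown to be noncontractible by Pettet and Souto \cite{PS}.

Several questions are not settled here. Theorem \ref{main} does not cover $3\leq g\leq30$ or the even genera from $32$ to $38$. The literal statement of \cite[Theorem 1.1]{Irmer} is neither used nor disproved. Theorem \ref{main} conflicts with the use of Thurston's retraction in \cite{IrmerRetract}, but it does not rule out some other spine of dimension $4g-5$.

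\textbf{Organisation of the paper.} Section \ref{defs} collects notation and the quoted results. Section \ref{polygons} translates questions about systoles into questions about coloured polygons. The polygons $X$ and $Y$ are built in Section \ref{proof}, where Theorem \ref{main} is proven. Theorem \ref{MS} and Proposition \ref{bdry} are proven in Section \ref{critical}, and Theorem \ref{local} in Section \ref{flows}. Section \ref{example} describes the example of smallest genus.

\section{Definitions and conventions}\label{defs}

The length of a closed geodesic $\gamma$ is a smooth function $L(\gamma)$ on $\Tg$. Near any point $x$, the systoles are among those of $x$. It follows that $\Pg$ is closed. It is also triangulable \cite[Section 2]{Irmer}, and is invariant under the extended mapping class group $\Gamma_g^\pm$, which includes the orientation-reversing classes.

\textbf{Cones of increase.} The cone of increase of $\fs$ is \textit{full} at $x$ if some tangent vector $v$ satisfies $dL(\gamma)(v)>0$ for every systole $\gamma$ of $x$. By linear duality, this fails exactly when a nontrivial combination of the $dL(\gamma)$ with nonnegative coefficients vanishes. The point $x$ is \textit{eutactic} if there is such a combination with all coefficients positive. The eutactic points are the critical points of $\fs$ \cite{Akrout}. A point that is not eutactic, but at which the cone is not full, is a \textit{boundary point} \cite{Schmutz}.

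\begin{Proposition}[Bers, Thurston; see {\cite[Proposition 2.2]{Irmer}}]\label{Bers}
If a finite set of simple closed geodesics does not fill, then at every point of $\Tg$ there is a tangent vector along which all their lengths have positive derivative.
\end{Proposition}

In particular, critical points and boundary points lie in $\Pg$.

\textbf{Smith theory.} A space will be called \textit{acyclic} if it has the mod $2$ \v Cech cohomology of a point. Contractible spaces are acyclic. A triangulable space is acyclic exactly when its reduced mod $2$ homology vanishes.

\begin{Theorem}[Smith; see {\cite[Chapter III, Section 7]{Bredon}}]\label{Smith}
If a finite $2$-group acts on an acyclic, finite-dimensional, separable metric space, then the fixed set is acyclic. In particular, it is nonempty and connected.
\end{Theorem}

\textbf{Right-angled polygons.} All polygons are compact, convex and right-angled, with labelled sides. The same symbol denotes a side and the complete geodesic containing it. The length of side $j$ is $x_j$, also written $x(j)$. Two nonadjacent sides $j,k$ have a common perpendicular inside the polygon, the \textit{diagonal} $jk$, of length $d(j,k)$. Each side is the diagonal joining its two neighbours. The other diagonals are \textit{inner}. In a pentagon, the side opposite two adjacent sides of lengths $x,x'$ has length $d$ with $\cosh d=\sinh x\sinh x'$.

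The $n$-gons form a connected manifold $\Rn$ of dimension $n-3$, embedded in $\mathbb R^n$ by the side lengths. Let $\nu_j\in\mathbb R^{2,1}$ be the inward unit normal to side $j$ in the hyperboloid model. A circuit of the polygon expresses the identity as a product of quarter turns and translations along the sides. Differentiating this product shows that the tangent space to $\Rn$ is given by
\begin{equation}\label{tangent}
\sum_j \dot x_j\,\nu_j=0 .
\end{equation}
Pairing with a point $p$ of the polygon gives
\begin{equation}\label{hinge}
\sum_j \sinh\bigl(\operatorname{dist}(p,j)\bigr)\,dx_j=0 .
\end{equation}

\textbf{Rows of semicircles.} A \textit{row} is a sequence of geodesics in the upper half-plane that are semicircles, with monotone centres $m_j$ and radii $r_j$, such that consecutive ones are orthogonal. Thus
\[
|m_{j+1}-m_j|=\sqrt{r_j^2+r_{j+1}^2}.
\]
Nonconsecutive members bound disjoint half-discs. The region above the row is convex, and its boundary contains one arc of each member, in order.

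The distance from the top of semicircle $j$ to its intersection with semicircle $j\pm1$ is $\arcsinh(r_j/r_{j\pm1})$. The lengths $x_j$ of the arcs are therefore related to the radii by
\begin{equation}\label{rec}
u_{j+1}=F(x_j-u_j),\qquad\text{where}\quad \sinh u_j=\frac{r_j}{r_{j-1}},\quad F(v)=\arcsinh\frac1{\sinh v}.
\end{equation}
Note that $F'(v)=-1/\sinh v$ for $v>0$.

The distance $d$ from a semicircle to a disjoint vertical line over $\xi$, and the distance $d'$ between semicircles bounding disjoint half-discs, satisfy
\begin{equation}\label{dist}
\cosh d=\frac{|m-\xi|}{r},\qquad \cosh d'=\frac{(m-m')^2-r^2-r'^2}{2rr'} .
\end{equation}

\section{Coloured polygons}\label{polygons}

A \textit{colouring} assigns to each side of an $n$-gon $P$ one of the basis elements $a,b,c$ of $G=(\mathbb Z/2)^3$. All three colours must occur, and adjacent sides must have different colours. Take copies $P_h$ of $P$ for $h\in G$, and glue $P_h$ to $P_{h+\kappa}$ along each side of colour $\kappa$. The result is a closed, connected hyperbolic surface $S(P)$, oriented by the parity of $h$. Its area is $4\pi(n-4)$, so its genus is
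\[
g=n-3 .
\]
The group $G$ acts on $S(P)$ with quotient $P$, and so embeds in $\Gamma_g^\pm$. The fixed set of a finite group in $\Tg$ is the Teichm\"uller space of the quotient orbifold. Hence $P\mapsto S(P)$ identifies $\Rn$ with $\Tg^G$. Set $\Q=\Pg\cap\Rn$.

Define the \textit{weighted length} $\ell(j,k)$ of a diagonal to be $d(j,k)$ if $j$ and $k$ have the same colour, and $2d(j,k)$ otherwise. The diagonal lifts to closed geodesics of length $2\ell(j,k)$. A diagonal is \textit{tight} if its weighted length is minimal. A side is \textit{single} if its neighbours have the same colour, and \textit{double} otherwise. The weighted length of a single side is $x_j$, and that of a double side is $2x_j$.

\subsection{Key lemmas}

\begin{Lemma}\label{systoles}
The systoles of $S(P)$ are exactly the lifts of the tight diagonals.
\end{Lemma}

\begin{proof}
Approximate a closed geodesic $\gamma$ by closed curves that avoid the vertices and cross the sides transversely. Each curve records a word in the sides, in which every colour occurs an even number of times. The word is nontrivial in the reflection group of $P$.

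\textit{Claim.} The word contains two distinct sides of the same colour, or a subsequence $j,k,j,k$ with $j$ and $k$ nonadjacent.

Suppose not. Then each side occurs an even number of times. Choose two equal letters $j$ that are as close together as possible. Any letter $k$ between them also occurs outside them, so $k$ is adjacent to $j$ and the two reflections commute. The two letters $j$ therefore cancel. By induction the word is trivial, which proves the claim.

Pass to a limit along a subsequence. The projection of $\gamma$ to $P$ is then a closed path that either touches two sides $j,k$ of the same colour, or touches nonadjacent sides in the order $j,k,j,k$. In both cases its length is at least $2\ell(j,k)$. Equality forces it to run back and forth along the diagonal $jk$.
\end{proof}

A $G$-invariant covector at a point of $\Rn$ is zero if it vanishes on the tangent space to $\Rn$. A linear relation among the differentials of tight diagonals on $\Rn$ thus gives a relation among the systoles on $\Tg$, by sharing each coefficient equally among the lifts. Conversely, relations on $\Tg$ restrict to $\Rn$. Eutaxy and fullness of the cone can therefore be tested on $\Rn$.

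\begin{Lemma}\label{isolated}
Suppose the tight diagonals of $X\in\Rn$ are exactly $n-2$ consecutive sides. Then $X$ is a critical point of $\fs$, a strict local maximum of $\fs|_{\Rn}$, and an isolated point of $\Q$.
\end{Lemma}

\begin{proof}
Let $p$ be the common vertex of the two other sides. Then \eqref{hinge} is a relation $\sum\alpha_j\,dx_j=0$ among the tight sides, with every $\alpha_j>0$. So $X$ is critical and lies in $\Q$.

The normals of the two other sides are linearly independent. By \eqref{tangent}, the lengths of the tight sides therefore embed a neighbourhood of $X$ as a hypersurface in $\mathbb R^{n-2}$, with tangent space $\sum\alpha_j\dot x_j=0$. Every nonzero tangent vector decreases some tight side, so $X$ is a strict local maximum. Moreover, the hypersurface is transverse to the ray from the origin through $X$.

Let $X'\in\Q$ be close to $X$. Its tight diagonals are among those of $X$. If one of the $n-2$ sides is not tight at $X'$, then $X'$ has two nonadjacent sides $j,k$ that are not tight. A lift of the diagonal $jk$ then crosses no systole, which is impossible in $\Q$. So all $n-2$ sides are tight, and $X'$ lies on the ray. Transversality gives $X'=X$.
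\end{proof}

A \textit{chain} is a sequence of geodesics $0,\dots,k$ in which consecutive ones are perpendicular and all turns are in the same direction. It is determined by the lengths $x_1,\dots,x_{k-1}$ of its segments. A chain is \textit{open} if it consists of consecutive sides of a polygon in which $0$ and $k$ are nonadjacent. The following is a version of Cauchy's arm lemma.

\begin{Lemma}\label{arm}
Suppose a chain with lengths $x_j$ is open, and let $d=d(0,k)$. If $\theta>1$ and $x_j'\geq\theta x_j$ for all $j$, then the chain with lengths $x'_j$ is open and its ends are at distance $d'\geq\theta d$. The inequality is strict if $k\geq3$.
\end{Lemma}

\begin{proof}
The case $k=2$ is trivial, so assume $k\geq3$. Place geodesic $0$ vertically over the origin, with side $0$ above side $1$. If the chain is open, then $1,\dots,k$ form a row. The recursion \eqref{rec}, started at $u_1=0$, then has $x_j-u_j>0$ for all $j<k$.

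Conversely, these inequalities give a row, say with increasing centres and $m_1=0$. The common perpendicular of $0$ and $k$ is centred at the origin and has radius $\sqrt{m_k^2-r_k^2}>m_{k-1}+r_{k-1}$. It therefore closes the chain up to a polygon. Since $F$ is decreasing, increasing the $x_j$ preserves the inequalities, and hence preserves openness.

Apply \eqref{tangent} to this closed-up polygon, and pair with the normal of the closing side. This gives
\[
\dot d=\sum_{j=1}^{k-1}\dot x_j\cosh\rho_j,
\]
where $\rho_j$ is the distance from side $j$ to the closing side. So $d$ increases with each $x_j$. Along the path $t\mapsto(tx_j)$ one has $t\dot d\geq\sum tx_j>d$, so $d/t$ is strictly increasing.
\end{proof}

\subsection{Tiled polygons}

The hyperbolic plane is tiled by regular right-angled pentagons. Let $\tau$ be their edge length, and set
\[
\phi=\frac{1+\sqrt5}{2},\qquad \lambda=\exp\tau .
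\]
Then $\cosh\tau=\phi$ and $\sinh\tau=\sqrt\phi$. Numerically, $\tau=1.06127\ldots$, $\lambda=2.89005\ldots$ and $\arcsinh(1/\lambda)=0.33945\ldots$. The \textit{size} of a side of a tiled polygon is its length divided by $\tau$.

Two adjacent tiles form a hexagon with sizes $(2,1,1,2,1,1)$. To \textit{extend} a tiled polygon along a side of size $2$ means to glue on this hexagon along that side. The effect on the sizes is
\[
(\dots,x,2,y,\dots)\longmapsto(\dots,x+1,1,2,1,y+1,\dots).
\]
A polygon is \textit{admissible} if it is obtained by extensions from one of the following:
\begin{itemize}
\item the octagon $(1,2)^4$ formed by the four tiles around a vertex;
\item the $15$-gon $(1,2,2)^5$ formed by the eleven tiles that meet a given tile.
\end{itemize}
In these two polygons, every edge of the tiling that enters the interior has an endpoint in the interior. Extensions preserve this property.

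\begin{Lemma}\label{tiling}
In an admissible polygon, every diagonal other than a side of size $1$ has length at least $2\tau$. Equality holds only for diagonals made of two edges of the tiling.
\end{Lemma}

\begin{proof}
Let $\mathrm{St}(j)$ be the union of all tiles with an edge on the geodesic $j$. It contains the closed $\tau$-neighbourhood of $j$. This neighbourhood meets $\partial\,\mathrm{St}(j)$ only at the far ends of the edges perpendicular to $j$.

If $\mathrm{St}(j)$ and $\mathrm{St}(k)$ share a tile, the diagonal $jk$ is an edge of that tile. Both its endpoints lie on the boundary of the polygon, so it is a side of size $1$. Otherwise the two sets have disjoint interiors, and $d(j,k)\geq2\tau$. In the case of equality, the midpoint of the diagonal lies on the boundary of both sets.
\end{proof}

\section{Proof of noncontractibility}\label{proof}

Fix an integer $i\geq1$. The polygons in this section have sides, in cyclic order,
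\[
E,\ B_0,\dots,B_{i+5},\ H_1,\dots,H_q,\ T_{i+4},\dots,T_0 .
\]
There are two types, one for each parity of the genus.
\[
\begin{array}{c|c|c}
 & \text{Type I} & \text{Type II}\\ \hline
q & 6 & 15\\
\text{sizes of }H_1,\dots,H_q & 1,2,2,1,2,1 & 1,2,2,2,2,1,2,2,1,2,2,1,2,2,1\\
\text{colours of }H_1,\dots,H_q & acacbc & acacac\,bcb\,aba\,cac\\
\text{colour of }T_{i+4} & a & b\\
w & 2 & 3\\
g=n-3 & 2i+15 & 2i+24
\end{array}
\]
The side $E$ has colour $c$. Every $B_j$, and every $T_j$ with $j\leq i$, has colour $a$ if $j\equiv i \pmod 2$ and colour $b$ otherwise. The sides
\[
M=\{T_{i+1},T_{i+2},T_{i+3}\}
\]
have colours $c,a,c$ respectively.

The double sides are then $B_0$, $T_0$, $T_i$, the $H_k$ of size $1$, and, in type II, also $T_{i+3}$.

\subsection{The polygon $Y$}

Let $Y^\circ$ be the admissible polygon with sides $R$, $B_{i+4}$, $B_{i+5}$, $H_1,\dots,H_q$, $T_{i+4}$, where $R,B_{i+4},B_{i+5},T_{i+4}$ have sizes $2,1,2,w$ and the $H_k$ have the sizes in the table. In type I, it is the octagon extended once. In type II, it is the $15$-gon extended once, and then extended again along the middle new side.

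Extend $Y^\circ$ along $R$, and then $i+3$ more times, always along the middle new side. Call the result $Y$. In $Y$, the sides $B_0,T_0$ have size $1$ and $T_{i+4}$ has size $w+1$. The side $E$ and all other $B_j,T_j$ have size $2$.

The sides along which these extensions were made become the diagonals $T_jB_j$, for $1\leq j\leq i+4$. They have length $2\tau$ and will be called \textit{rungs}. The perpendicular bisector of $E$, the \textit{axis}, bisects all the rungs at intervals of $\tau$.

\begin{Lemma}\label{Y}
The minimal weighted length in $Y$ is $2\tau$, and $Y\in\Q$.
\end{Lemma}

\begin{proof}
Every side of size $1$ is double, so Lemma \ref{tiling} gives $\ell\geq2\tau$ for all diagonals. The rung $D=T_{i+2}B_{i+2}$ is tight. So is every side except $T_i$, $T_{i+4}$ and, in type II, $T_{i+3}$.

The rung $D$ cuts $Y$ into two discs. In each disc, the sides that are not tight are either one side or two adjacent sides. Cut $S(Y)$ along the lifts of $D$ and of the tight sides. Each piece then consists of two copies of a disc joined along a side, or four copies around a vertex. So the pieces are discs.
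\end{proof}

\subsection{The polygon $X$}

\begin{Proposition}\label{X}
If $i\geq8$, there is a polygon $X$ with the same colouring whose tight diagonals are exactly the sides other than $T_{i+3}$ and $T_{i+4}$. Their weighted length $s$ satisfies $2\tau<s<2\tau+\frac1{2000}$.
\end{Proposition}

\begin{proof}
Let $s=2\tau+\delta$ with $0\leq\delta\leq\frac1{2000}$, and set $\theta=s/2\tau$. Prescribe length $s$ for single sides and $s/2$ for double sides, except for $T_{i+3}$ and $T_{i+4}$, which are left free. Apart from $T_i$, every prescribed length is $\theta$ times the corresponding length in $Y$.

\textit{Step 1: two rows.} Place $E$ on a semicircle centred at $0$, symmetrically about the imaginary axis, with the polygon to lie below it. The prescribed lengths determine the two sequences
\[
B_0,\dots,B_{i+5},H_1,\dots,H_q,T_{i+4}\qquad\text{and}\qquad T_0,\dots,T_{i+3}.
\]
The first starts on the left and runs to the right. The second starts on the right and runs to the left. They are mirror images up to $B_i$ and $T_i$. Scale so that $r(B_i)=r(T_i)=1$.

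The vertex $E\cap T_0$ is at distance $F(s/2)$ from the top of $T_0$, and the side $T_0$ runs away from the top. So the recursion \eqref{rec} starts with
\[
u(B_1)=u(T_1)=F\bigl(s/2+F(s/2)\bigr).
\]
Both sequences are rows as long as the arguments of $F$ remain positive.

A star will denote values at $\delta=0$. There the first sequence consists of sides of $Y$, placed with its axis vertical. It is a row, since $\infty$ is on the inner side of every side of $Y$ except $E$. The rungs give
\[
r^*(B_j)=\lambda^{i-j},\quad m^*(B_j)=-\phi\lambda^{i-j},\quad r^*(T_{i+4})=\lambda^{-4},\quad m^*(T_{i+4})=\phi\lambda^{-4}.
\]
In $Y$, the side $T_{i+4}$ has length $(w+1)\tau$ and is followed by a semicircle of radius $\lambda^{-3}$. Hence
\[
u^*(T_{i+4})=(w+1)\tau-\arcsinh(1/\lambda)>w\tau+0.72 .
\]
In the second row, \eqref{rec} gives $T_{i+1},T_{i+2},T_{i+3}$ the starred radii $\sqrt\phi$, $1$ and $\rho=0.5246\ldots$. The corresponding values of $u^*$ are $1.061\ldots$, $0.721\ldots$ and $0.503\ldots$.

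\textit{Step 2: dependence on $\delta$.} Each prescribed length exceeds its starred value by an amount between $0$ and $\delta$. So does $s/2+F(s/2)$, because $\sinh(s/2)>1$. For $v\geq x_j^*-u_j^*$ one has $|F'(v)|\leq r^*_{j+1}/r^*_j$. By induction, both sequences are rows for all $\delta$ in the range, and
\begin{equation}\label{perturb}
u_k^*-\delta\sum_{j}\frac{r_k^*}{r_j^*}\ \leq\ u_k\ \leq\ u_k^*,
\end{equation}
where $j$ runs over the predecessors of $k$ in its row.

For $k=B_j$ the sum is less than $1/(\lambda-1)<0.53$. For $k\in M$ it is less than $3$.

For $k=T_{i+4}$, put $\kappa_j=r^*(T_{i+4})/r_j^*$. The $B_j$ contribute less than $\lambda^2/(\lambda-1)<4.5$ to the sum. The recursion \eqref{rec} takes the form
\[
\kappa_{j+1}=\sqrt{\kappa_{j-1}^2+\kappa_j^2}\,\sinh x^*_j-\kappa_{j-1}\cosh x^*_j ,
\]
with $\kappa(B_{i+5})=\lambda$ and $\kappa(H_1)=\lambda^2$. To one decimal place, the values of $\kappa(H_1),\dots,\kappa(H_q)$ are
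\begin{align*}
\text{I:}\quad& 8.4,\ 6.6,\ 8.4,\ 15.9,\ 9.4,\ 8.6;\\
\text{II:}\quad& 8.4,\ 6.6,\ 8.4,\ 15.9,\ 38.6,\ 104.5,\ 79.2,\ 97.2,\\
& 180.4,\ 103.4,\ 91.8,\ 131.2,\ 55.1,\ 30.0,\ 24.8 .
\end{align*}
As a check, the next term is $\kappa(T_{i+4})=1$ in both cases. The whole sum is less than $1000$. Therefore \eqref{perturb} gives
\begin{equation}\label{bounds}
\frac{r(B_{j+1})}{r(B_j)}>0.345,\qquad u_k>0.5\ \ (k\in M),\qquad u(T_{i+4})>\theta w\tau\geq s .
\end{equation}
It also shows that every radius after $B_i$ or $T_i$ is at most its starred value.

\textit{Step 3: closing up.} The two rows join into a single row precisely when $2m(T_i)=\Lambda$. Here $\Lambda$ is the sum of $\sqrt{r_j^2+r_k^2}$ over consecutive pairs in the list
\[
B_i,\dots,B_{i+5},H_1,\dots,H_q,T_{i+4},T_{i+3},\dots,T_i .
\]
By Step 2,
\[
\Lambda\leq\Lambda^*=\phi(1+\lambda^{-4})+\sqrt{\lambda^{-8}+\rho^2}+\sqrt{\rho^2+1}+2\phi=6.531\ldots
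\]
At $\delta=0$ one has $2m(T_i)=2\phi<\Lambda^*$.

Put $z_j=m(T_j)/r(T_j)$. By \eqref{dist} and the pentagon formula,
\[
z_1=\sinh^2(s/2)\geq\phi+2.05\,\delta .
\]
For $1\leq j<i$, let $y=r(T_j)/r(T_{j+1})$, so that $y\geq\lambda$. Since $\sqrt{1+\lambda^2}=\phi(\lambda-1)$, induction gives
\[
z_{j+1}=yz_j-\sqrt{1+y^2}\ \geq\ \phi+\lambda(z_j-\phi).
\]
At $\delta=\frac1{2000}$ it follows that
\[
m(T_i)=z_i\geq\phi+2.05\,\lambda^7/2000>3.34,
\]
and so $2m(T_i)>\Lambda$.

The intermediate value theorem gives a $\delta$ strictly between $0$ and $\frac1{2000}$ for which the rows join. The region above the joined row and below $E$ is the polygon $X$. By \eqref{bounds}, its two free sides satisfy
\[
x(T_{i+4})>u(T_{i+4})>s,\qquad x(T_{i+3})>\arcsinh\frac{r(T_{i+3})}{r(T_{i+4})}>\arcsinh(0.52^3\lambda^4)>s .
\]

\textit{Step 4: the inner diagonals.} It remains to show that every inner diagonal has $\ell>s$. Note that $s<2.124$ and $\cosh(s/2)<1.619$. There are five cases.

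(a) \textit{Neither end is in $M$.} Consider the chain between the two ends that avoids $M$. Its lengths are $\theta$ times those in $Y$. Lemmas \ref{arm} and \ref{tiling} give $d>2\tau\theta=s$.

(b) \textit{One end is in $M$ and the other is one of $E,T_0,\dots,T_i$.} The chain $E,T_0,\dots,T_{i+3}$ has lengths
\[
\theta\tau\,(1,\underbrace{2,\dots,2}_{i-1},1,2,2).
\]
These are $\theta$ times the lengths of the chain $E,B_0,\dots,H_4$ in the type I polygon $Y$ with parameter $i-6$. The same two lemmas give $d>s$.

(c) \textit{The diagonal is $T_{i+1}T_{i+4}$.} The pentagon formula gives $\cosh d\geq\sinh^2s>\cosh s$.

For the last two cases, let $V$ be the vertical line through the centre of $T_{i+4}$. It separates $M$ from all the $B_j$ and $H_k$. It meets $T_{i+4}$ perpendicularly, at distance $u(T_{i+4})>\theta w\tau$ from $H_q$. Compare the chain $B_{i+5},H_1,\dots,T_{i+4},V$ with the chain $B_{i+5},H_1,\dots,T_{i+4},R$ of $Y^\circ$. Lemmas \ref{arm} and \ref{tiling} give
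\[
d(H_k,V)\geq s,\qquad d(B_{i+5},V)\geq s/2 .
\]

(d) \textit{One end is in $M$ and the other is $H_k$.} Then $d>d(H_k,V)\geq s$.

(e) \textit{One end is in $M$ and the other is $B_j$.} Put $y_j=\cosh d(B_j,V)$, so that $y_{i+5}>1.614$. With $\sigma=r(B_{j+1})/r(B_j)>0.345$, formula \eqref{dist} gives
\[
y_j=\sqrt{1+\sigma^2}+\sigma y_{j+1}.
\]
By downward induction $y_j>1.614$ for all $j$, and so $d(B_j,V)>1.05$.

For $k=i+1$ or $i+2$, the centre of $T_k$ lies to the right of $V$ by more than
\[
\sqrt{r(T_k)^2+r(T_{k+1})^2}+r(T_{k+1})=r(T_k)\exp u(T_{k+1}).
\]
Hence $\cosh d(T_k,V)>\exp(0.5)$, which gives $d(T_k,V)>1.08$. Therefore $d(T_k,B_j)>2.13>s$.

Finally, the centre of $T_{i+3}$ lies to the right of $V$ by more than $r(T_{i+3})$. Also $r(T_{i+3})<0.525$ and $r(B_j)>0.345^5$. Formula \eqref{dist} gives
\[
\cosh d(T_{i+3},B_j)\ \geq\ y_j+\frac{(y_j^2-1)\,r(B_j)}{2\,r(T_{i+3})}\ >\ 1.62\ >\ \cosh(s/2).
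\]
The side $T_{i+3}$ has colour $c$ and $B_j$ does not, so $\ell=2d>s$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
For $i\geq8$, type I realises every odd genus $g\geq31$, and type II realises every even genus $g\geq40$. By Proposition \ref{X} and Lemma \ref{isolated}, $X$ is an isolated point of $\Q$. By Lemma \ref{Y}, $Y\in\Q$, and $Y\neq X$ because $s>2\tau$. So the fixed set $\Q$ of $G$ in $\Pg$ is disconnected. By Theorem \ref{Smith}, $\Pg$ is not acyclic. A retract of the contractible space $\Tg$ would be contractible, so $\Pg$ is not a retract.
\end{proof}

\section{Critical points and boundary points}\label{critical}

The polygon $X$ is a critical point by Lemma \ref{isolated}. This section determines the nature of $Y$.

\begin{Proposition}\label{Ycrit}
For every $i\geq1$, the polygon $Y$ is a critical point of $\fs$ in type I, and a boundary point in type II.
\end{Proposition}

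\begin{proof}
Reflection in the rung $D$ preserves the geodesics $T_{i+2}$ and $B_{i+2}$. It exchanges $T_i$ with $T_{i+4}$, and $T_{i+1}$ with $T_{i+3}$. Let $p$ be the midpoint of the side $T_i$ in type I, and the vertex $T_i\cap T_{i+1}$ in type II. Its mirror image $p'$ lies on the side $T_{i+4}$.

The diagonal $D$ cuts every polygon in $\Rn$ into two polygons. At $Y$, apply \eqref{hinge} to one piece at $p$ and to the other at $p'$, and add the results. By symmetry, the two parts of $T_{i+2}$ receive equal coefficients, and so do the two parts of $B_{i+2}$. The sum is therefore a relation
\begin{equation}\label{relation}
\alpha_D\,d\ell(D)+\sum_j\alpha_j\,dx_j=0,\qquad \alpha_D>0,\quad \alpha_j\geq0 .
\end{equation}
In type I, $\alpha_j$ vanishes exactly for $T_i$ and $T_{i+4}$. In type II, it vanishes exactly for $T_i,T_{i+1},T_{i+3},T_{i+4}$. Only tight diagonals appear in \eqref{relation}, so the cone of increase is not full.

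\textit{Type I.} The normals of $T_i$ and $T_{i+4}$ are independent. By \eqref{tangent}, the differentials of the other sides span the cotangent space of $\Rn$. Every remaining tight diagonal can therefore be added to \eqref{relation} with a small positive coefficient, at the cost of a small change in the positive $\alpha_j$. So $Y$ is eutactic.

\textit{Type II.} Four vectors in $\mathbb R^{2,1}$ are dependent. So there is a nonzero tangent vector $v$ that changes only the lengths of $T_i,T_{i+1},T_{i+3},T_{i+4}$. If $v$ did not change $T_{i+1}$, pairing \eqref{tangent} with $p'$ would show that it does not change $T_i$, and then $v=0$. Choose the sign of $v$ so that the tight side $T_{i+1}$ gets longer.

All other tight diagonals are stationary along $v$:
\begin{itemize}
\item The other tight sides are stationary by the choice of $v$.
\item The rung $D$ is stationary by \eqref{relation}.
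\item An inner diagonal with no end in $M$ is determined by a chain of stationary sides.
\item By Lemma \ref{tiling}, a tight inner diagonal with an end in $M$ is a rung. It must be $D$, because the other two rungs meeting $M$ join sides of different colours.
\end{itemize}
So no relation has all coefficients positive, and $Y$ is not eutactic.
\end{proof}

Type II realises every even genus $g\geq26$, which proves Proposition \ref{bdry}.

\begin{proof}[Proof of Theorem \ref{MS}]
By Lemma \ref{isolated} and Proposition \ref{Ycrit}, the set $Z$ contains both $X$ and $Y$. It is $G$-invariant, and $Z^G\subset\Q$ has $X$ as an isolated point. So $Z^G$ is disconnected, and Theorem \ref{Smith} shows that $Z$ is not acyclic.
\end{proof}

\section{Flows on the Thurston spine}\label{flows}

This section finds a point at which $\fs$ can be increased within $\Rn$ but not within $\Q$. Write $f=\fs|_{\Rn}=2\min\ell$, and assume $i\geq8$.

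The sets $\{f\geq t\}$ are compact for $t>0$. Indeed, on such a set all diagonals have length at least $t/4$. Each side then has a collar of that width inside the polygon, so its length is bounded in terms of the area. These upper and lower bounds prevent the polygon from degenerating.

\begin{Lemma}\label{accumulate}
Suppose the cone of increase is not full at $x\in\Rn$. Let $U$ be a component of $\{f>f(x)\}$ with $x\in\overline U$. Then $x$ is a limit of points of $U\cap\Q$.
\end{Lemma}

\begin{proof}
Use a Euclidean chart centred at $x$. A nonnegative relation among the tight diagonals gives a constant $K$ with $f(y)\leq f(x)+K|y|^2$ near $x$.

Only finitely many subsets of the tight diagonals of $x$ have lifts that do not fill. For each of them, average the vector given by Proposition \ref{Bers} over $G$. This yields an $\eta>0$ such that, at every $y\notin\Q$ near $x$, the one-sided derivative of $f$ in some unit direction exceeds $\eta$.

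Suppose $U\cap\Q$ misses a small ball $\{|y|\leq\epsilon\}$, where $K\epsilon<\eta/2$. Choose $y_0\in U$ with $|y_0|<\epsilon/2$, and maximise
\[
f(y)-\eta|y-y_0|
\]
over the part of $\overline U$ in the ball. The maximum is at least $f(y_0)>f(x)$, so it is attained in $U$. It is not attained on the sphere $|y|=\epsilon$, where the function is at most $f(x)+K\epsilon^2-\eta\epsilon/2<f(x)$. At an interior point of the ball that lies in $U$, the function can be increased. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{local}]
For $0<t<f(X)$, let $U_t$ be the component of $\{f>t\}$ containing $X$. For small $t$ it contains $Y$, since $\Rn$ is connected. For $t$ close to $f(X)$, Lemma \ref{isolated} gives $U_t\cap\Q=\{X\}$. Set
\[
t_0=\sup\{t\mid U_t\cap\Q\neq\{X\}\},\qquad U=U_{t_0},\qquad A=\bigcap_{t<t_0}\overline{U_t}.
\]
Then $U\cap\Q=\{X\}$. The set $A$ is compact and connected, and $\overline U\subset A\subset\{f\geq t_0\}$. Since $\Q\setminus\{X\}$ is closed, compactness shows that $A$ contains a point $x$ of $\Q\setminus\{X\}$.

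By Lemma \ref{accumulate}, the cone of increase is full at every point of $\partial U$. Near such a point, $f$ is strictly increasing in one coordinate of a suitable chart. So $\{f>t_0\}$ is locally the region above the graph of a continuous function, and $\{f\geq t_0\}$ is locally its closure. This connected region lies in $U$. It follows that $\overline U$ is open and closed in $\{f\geq t_0\}$, and hence that $A=\overline U$.

Thus $x\in\partial U$, and the cone of increase at $x$ is full. Near $x$, the set $\{f>f(x)\}$ lies in $U\setminus\{X\}$, and so misses $\Q$. For a small ball $N$, the set in the statement of the theorem is therefore $G$-invariant and has no $G$-fixed point. By Theorem \ref{Smith} it is not contractible. The last assertion holds because $G$ is a group of isometries of $x$.
\end{proof}

An equivariant semiflow on $\Pg$ preserves $\Q$, so it cannot move $x$ upwards. This gives the following.

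\begin{Corollary}
For $g$ as in Theorem \ref{main}, no continuous $\Gamma_g^\pm$-equivariant semiflow on $\Pg$ strictly increases $\fs$ at every point other than the critical points and boundary points.
\end{Corollary}

\section{Example: genus 31}\label{example}

The smallest case of the construction is type I with $i=8$. The polygons have $34$ sides. Starting from $E$, their colours are
\[
c\;(ab)^7\;acacbc\;acac\;a(ba)^4 .
\]
The polygon $Y$ is a union of $30$ regular pentagons, with sizes
\[
2,\ 1,\ \underbrace{2,\dots,2}_{13},\ 1,2,2,1,2,1,\ 3,\ \underbrace{2,\dots,2}_{11},\ 1 .
\]
The surface $S(Y)$ is a critical point with systole length $4\tau=4.2451\ldots$.

The polygon $X$ has $26$ single tight sides, each lifting to two curves, and $6$ double tight sides, each lifting to one. So $S(X)$ has $58$ systoles, and they cut it into two discs. Its systole length exceeds that of $S(Y)$ by less than $10^{-3}$. The two surfaces are critical points with the same group $G$ of symmetries, but no path of $G$-symmetric surfaces with filling systoles joins them.

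\begin{thebibliography}{99}

\bibitem{Akrout} H. Akrout, Singularit\'es topologiques des systoles g\'en\'eralis\'ees, \textit{Topology} \textbf{42} (2003), 291--308.

\bibitem{ACIS} N. An, J. Chen, I. Irmer and P. Schmutz Schaller, The Thurston spine and equivariant cell decompositions in genus 2, arXiv:2609.38254.

\bibitem{AII} N. An, F. Ihringer and I. Irmer, Small genus, small index critical points of the systole function, arXiv:2504.17316.

\bibitem{Bredon} G. E. Bredon, \textit{Introduction to Compact Transformation Groups}, Academic Press, 1972.

\bibitem{FBdim} M. Fortier Bourque, The dimension of Thurston's spine, arXiv:2211.08923.

\bibitem{FBfail} M. Fortier Bourque, Failure of the well-rounded retract for Outer space and Teichm\"uller space, arXiv:2303.07893.

\bibitem{GW} Y. Gao and Z. Wang, Thurston spine in a Teichm\"uller curve, arXiv:2509.24141.

\bibitem{IrmerRetract} I. Irmer, An equivariant deformation retraction of the Thurston spine, arXiv:2211.03429.

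\bibitem{Irmer} I. Irmer, The Morse--Smale property of the Thurston spine, \textit{SIGMA} \textbf{21} (2025), 027, arXiv:2401.05734.

\bibitem{Ji} L. Ji, Well-rounded equivariant deformation retracts of Teichm\"uller spaces, arXiv:1302.0877.

\bibitem{PS} A. Pettet and J. Souto, The spine which was no spine, arXiv:0705.0170.

\bibitem{Schmutz} P. Schmutz Schaller, Systoles and topological Morse functions for Riemann surfaces, \textit{J. Differential Geom.} \textbf{52} (1999), 407--452.

\bibitem{Thurston} W. P. Thurston, A spine for Teichm\"uller space, unpublished preprint, 1985.

\end{thebibliography}

\end{document}
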